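\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bt}{\mathbf t}
\newcommand{\bP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbf E}
\newcommand{\bd}{\mathbf d}
\newcommand{\fd}{\mathfrak d}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}

\title[Shortest paths in critical BRW]{Shortest paths in the range of critical branching random walk on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

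\begin{document}

\begin{abstract}
We study graph distances in the range of a critical branching random walk. In the critical dimension $d=4$, the range of a walk with $n$ individuals has vanishing density and Euclidean diameter of order $n^{1/4}$, while its ancestral lines have length of order $n^{1/2}$. We prove that its graph diameter is at most of order $n^{1/4}\sqrt{\log n}$, so that the chemical distance exponent equals $1$. The corresponding bound holds between the starting point and a distant set that the walk is conditioned to hit. In the continuum, any two points of the range of four-dimensional super-Brownian motion are joined within the range by a curve of Hausdorff dimension $1$. These are the branching counterparts of open problems for planar random walk and planar Brownian motion. The proof also gives the order $n^{1/4}$ for $d\le3$ and the upper bound $n^{3/8}$ for $d=5$.
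\end{abstract}

\maketitle

\section{Introduction}

Critical branching random walk (CBRW) on $\Z^4$ resembles ordinary random walk on $\Z^2$ in many ways. The density of its range vanishes logarithmically, as shown by Le Gall and Lin \cite{LL16}. Zhu \cite{Zhu} found the logarithmic correction in the probability of hitting a distant point. Chen and Lin \cite{CL}, answering a question of Le Gall and Merle \cite{LGM}, proved that the number of visits to such a point is logarithmic, with an exponential limit law. Berestycki, Hutchcroft and Jego \cite{BHJ} described the thick points.

These results tell us how many sites are visited and how often. The present work concerns the way the visited sites are connected. For the planar walk, the length of the shortest path in the range is a long-standing open problem. We determine the exponent of this length for CBRW in its own critical dimension.

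\subsection{Context}

Let $\{p_k\}_{k\ge0}$ be an offspring law and $\mu$ a jump law on $\Z^d$. We assume throughout that
\begin{equation}\label{H}
\begin{gathered}
\textstyle\sum_k kp_k=1,\qquad \sigma^2:=\sum_k(k-1)^2p_k\in(0,\infty),\\
\mu\text{ is symmetric, and its support is finite and generates }\Z^d.
\end{gathered}
\end{equation}
These are the four-dimensional hypotheses of \cite{CL}. They imply $p_0>0$.

Under $\bP_x$, let $\T$ be a Bienaym\'e--Galton--Watson tree with this offspring law, and let $(S_u)_{u\in\T}$ be the $\mu$-walk indexed by $\T$ with its root at $x$. We omit $x$ when $x=0$. Write $|u|$ for the generation of $u$, $d_\T$ for the distance in the tree, $Z_k$ for the size of generation $k$, and $Z_\T(K)=\#\{u:S_u\in K\}$. When we condition on $\#\T=n$, we only consider values of $n$ for which this event has positive probability.

The range $\cR=\{S_u:u\in\T\}$ is a connected graph, in which the position of each individual is joined to that of its parent. Its graph distance $\bd$ is the \emph{chemical distance}, and $\diam\cR$ is the diameter for $\bd$. We put $\bd(x,y)=\infty$ if $y\notin\cR$. Given $\#\T=n$, Euclidean distance and genealogy show that $\diam\cR$ lies between the orders $n^{1/4}$ and $n^{1/2}$.

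\begin{itemize}
\item For ordinary random walk, the question goes back to Burdzy and Lawler \cite{BL}. Its continuum form is Burdzy's \emph{percolation dimension} \cite{Bu}, the least Hausdorff dimension of a curve contained in the range. In the plane this is one of the open problems in \cite{MP}. The value lies in $[1,5/4]$ by \cite{Zhan}. The exponent is conjectured to be $1$; see \cite{BH} and the simulations in \cite{ZDH}.
\item Shiraishi \cite{Sh} and B\"aumler and Hutchcroft \cite{BH} recently proved that a distance exponent exists for Brownian traces. Its value is unknown in dimensions $2$ and $3$.
\item For CBRW in high dimensions, Ben Arous, Cabezas and Fribergh \cite{BCF} showed that the range is tree-like at large scales and found the scaling limit of the random walk on it. J\'arai and Nachmias \cite{JN} showed that loops matter in low dimensions, by bounding resistances in the oriented space-time trace.
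\end{itemize}
For $\cR$ in dimension $4$, we know of no earlier polynomial improvement of the bound $n^{1/2}$.

\subsection{Main results}

We begin with the critical dimension.

\begin{theorem}\label{main}
Let $d=4$ and assume \eqref{H}. There are $c,C>0$ such that, for all $n\ge2$ and $\lambda\ge1$,
\[
\bP\Big(\diam\cR>\lambda\, n^{1/4}\sqrt{\log n}\ \Big|\ \#\T=n\Big)\le Ce^{-c\sqrt\lambda}.
\]
Moreover,
\begin{equation}\label{lower}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\bP\big(\diam\cR<\varepsilon n^{1/4}\,\big|\,\#\T=n\big)=0 .
\end{equation}
\end{theorem}

Thus $\diam\cR=n^{1/4+o(1)}$ in probability. The next statement uses the conditioning of \cite{LGM,CL}.

\begin{theorem}\label{hit}
Let $d=4$, assume \eqref{H}, and let $K\subset\Z^4$ be finite and nonempty. Then
\[
\lim_{\lambda\to\infty}\limsup_{\|x\|\to\infty}
\bP_x\Big(\max_{y\in K}\bd(x,y)>\lambda\|x\|\sqrt{\log\|x\|}\ \Big|\ Z_\T(K)\ge1\Big)=0 .
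\]
\end{theorem}

Since always $\bd(x,y)\ge c\|x-y\|$, this is sharp up to the factor $\sqrt{\log\|x\|}$.

We turn to the scaling limit. Let $\be$ be a normalized Brownian excursion, and let $(\widehat W_s)_{0\le s\le1}$ be the tip of the Brownian snake in $\R^4$ driven by $\be$; see \cite{LG}. The set $\widehat W([0,1])$ is the support of the integrated super-Brownian excursion. It has zero Lebesgue measure.

\begin{theorem}\label{snake}
Almost surely, any two distinct points of $\widehat W([0,1])\subset\R^4$ are joined by a curve in $\widehat W([0,1])$ that is H\"older continuous of every order smaller than $1$. This curve has Hausdorff dimension $1$.
\end{theorem}

By scaling, the same holds under the excursion measure of the snake. It then holds for the range of super-Brownian motion started from $\delta_0$, which is a union of ranges of snake excursions from $0$. By projection, it also holds for $d\le3$.

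The proof of Theorem \ref{main} gives the following in the neighbouring dimensions.

\begin{theorem}\label{other}
Assume \eqref{H}. The conclusions of Theorem \ref{main} hold with $n^{1/4}\sqrt{\log n}$ replaced by $n^{1/4}$ when $d\le3$, and by $n^{3/8}$ when $d=5$.
\end{theorem}

\subsection{Further discussions}

Here is the idea in dimension $4$. Follow an ancestral line of length $\ell$, adding its side branches as it goes. After its last visit to the chemical ball of radius $k$, the line is a random walk that escapes from that ball. The tip of the line is a typical individual of the tree built so far. The number of such last visits is therefore governed by
\[
\E\Big[\sum_z L(z)\psi(z)\Big].
\]
Here $L(z)$ is the occupation time of $z$, and $\psi(z)$ is the probability of escaping, from $z$, the largest chemical ball that does not contain $z$.

The squares $\psi(z)^2$ are bounded by increments of capacity. Hence $\sum_z\psi(z)^2=O(\ell)$, whatever the shape of the balls. Also $\E\sum_zL(z)^2=O(\ell\log\ell)$, and the tree survives for a time of order $\ell$ with probability $O(1/\ell)$. The Cauchy--Schwarz inequality gives $\sqrt{\ell\log\ell}$. The argument does not apply to planar random walk, because the endpoint of a path is not a typical point of the path.

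The closest precedent is the work of Ding and Wirth \cite{DW} on level sets of the planar metric graph free field, which followed Ding and Li \cite{DL}. The idea of summing squared harmonic measures along growing chemical balls comes from there. They rely on a martingale given by the Markov property of the field. We replace it by the last-exit decomposition just described. The passage from averages to exponential tails in Section \ref{boot}, and the nested construction of curves in Section \ref{curves}, are close to arguments used for Brownian traces in \cite{Sh,BH}.

We expect that the factor $\sqrt{\log n}$ can be removed and that the curves in Theorem \ref{snake} can be chosen rectifiable. We prove neither statement. We also do not determine the exponent for $d=5$.

\subsection{Outline of the paper}

Section \ref{prelim} recalls the spinal decomposition and states two lemmas on random walk, which are proved in Appendix \ref{app}. Section \ref{spine} bounds distances along the spine. Theorems \ref{main}, \ref{hit} and \ref{other} are proved in Section \ref{discrete}, and Theorem \ref{snake} in Section \ref{cont}. Positive constants $c,C$ may depend on the two laws and may change from line to line.

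\section{Preliminaries}\label{prelim}

A \emph{spatial tree} is a finite rooted plane tree with a position in $\Z^d$ at each vertex. For $u\in\T$, let $\T_u$ be the spatial tree formed by $u$ and its descendants. Let $\T^u$ be the spatial tree obtained by deleting the strict descendants of $u$. The height of $\T$ is $H(\T)$.

\subsection{Change of measure and spinal decomposition}

We use the size-biased tree of \cite{LPP}. Under $\Q_x$ there is a spine $(w_t)_{t\ge0}$ starting at $x$. The individual $w_t$ has $k$ children with probability $kp_k$, and a uniformly chosen child is $w_{t+1}$. The other children start independent ordinary CBRWs, called the \emph{bushes} attached to $w_t$. All jumps are independent with law $\mu$, so $X_t:=S_{w_t}$ is a random walk.

For $s\le t$, let $\T[s,t]$ consist of $w_s,\dots,w_t$ and the bushes attached to $w_s,\dots,w_{t-1}$. Note that $w_t$ is a leaf of $\T[s,t]$. Given $\T[0,t]$, the process $(\T[t,t+i])_{i\ge0}$, translated by $-X_t$, has the law of $(\T[0,i])_{i\ge0}$ under $\Q=\Q_0$. The same is true at stopping times.

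The many-to-one formula states that, for $F\ge0$,
\begin{equation}\label{m21}
\E_x\Big[\sum_{|u|=t}F(\T^u,u,\T_u)\Big]=\E_{\Q_x}\big[F(\T[0,t],w_t,\T')\big],
\end{equation}
where, given $\T[0,t]$, the tree $\T'$ has law $\bP_{X_t}$. With probability $p_0$ the tree $\T'$ is a single vertex, and $\T^u=\T$ when $u$ is a leaf. Therefore
\begin{equation}\label{leaf}
\E_{\Q}\big[F(\T[0,t],w_t)\big]\le\frac1{p_0}\,\E\Big[\sum_{|u|=t}F(\T,u)\Big].
\end{equation}

We need the classical estimates
\begin{equation}\label{kolm}
\bP(Z_k>0)\le C/k,\qquad cn^{-3/2}\le\bP(\#\T=n)\le Cn^{-3/2},
\end{equation}
the second for admissible $n$. We also need the bound of Addario-Berry, Devroye and Janson \cite{ADJ}, valid under finite variance:
\begin{equation}\label{adj}
\bP(H(\T)\ge k\mid\#\T=n)\le Ce^{-ck^2/n}.
\end{equation}
Together they give, for $k\ge1$,
\begin{equation}\label{local}
\sup_n\bP(\#\T=n,\ H(\T)\ge k)\le Ck^{-3}.
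\end{equation}

Finally, consider ordered pairs $(u,v)$ whose most recent common ancestor lies in a given generation, and which are respectively $i$ and $j$ generations later. The expected number of such pairs is $1$ if $ij=0$ and $\sigma^2$ otherwise. By symmetry of $\mu$, the difference $S_u-S_v$ has the law of $X_{i+j}$. Hence, for $F\ge0$ and $k\ge1$,
\begin{equation}\label{pairs}
\E\Big[\sum_{|u|,|v|\le k}F(S_u-S_v)\Big]\le Ck\sum_{i=0}^{2k}(i+1)\,\E_\Q[F(X_i)].
\end{equation}

\subsection{Results for random walk on $\Z^d$}\label{rw}

We use the standard bound (see \cite[Chapter 2]{LaLi})
\begin{equation}\label{heat}
\Q(X_t=z)\le C(1+t)^{-d/2}e^{-c\|z\|^2/(1+t)} .
\end{equation}
The Dirichlet form of the walk is
\[
\cE(f)=\frac12\sum_{z,z'}\mu(z'-z)\big(f(z)-f(z')\big)^2 .
\]
Given an integer $\ell\ge2$, let $\theta$ be an independent time with $\Q(\theta\ge t)=(1-1/\ell)^t$ for $t\ge0$. For a finite set $B$, put
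\[
h_B(z)=\Q_z(X_i\in B\text{ for some }0\le i\le\theta).
\]

\begin{lemma}\label{energy}
Let $A\ge1$ and $B_0\subset B_1\subset\dots\subset\{z:\|z\|\le A\sqrt\ell\}$. Then
\[
\sum_{k\ge0}\cE(h_{B_{k+1}}-h_{B_k})\le C_A\,\ell^{d/2-1}.
\]
\end{lemma}

The second lemma is used only for Theorem \ref{snake}. It concerns simple random walk on $\Z^4$, whose Green function satisfies $g(z,z')\asymp(1+\|z-z'\|)^{-2}$. The energy of a measure $\nu$ is $I(\nu)=\sum_{z,z'}\nu(z)\nu(z')g(z,z')$. For a cube $V$ of side $R$, let $V^*$ be the concentric cube of side $3R$. Let $\cE_{V^*}$ be the part of $\cE$ coming from edges inside $V^*$.

\begin{lemma}\label{poincare}
Let $\nu$ be a finite measure on $V$ and $\nu'$ a probability measure on $V$. If $f$ vanishes on the support of $\nu'$, then
\[
\Big|\sum_z\nu(z)f(z)\Big|\le C\big(1+R\sqrt{I(\nu')}\big)\sqrt{I(\nu)\,\cE_{V^*}(f)} .
\]
\end{lemma}

\section{Distances along the spine}\label{spine}

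For a spatial tree $\bt$ and an integer $m\ge1$, declare $S_u$ and $S_v$ adjacent when $d_\bt(u,v)\le m$. Let $\bd_m^\bt$ be the resulting graph distance on the positions of $\bt$. Thus $\bd_1^\T=\bd$. Enlarging the tree can only decrease these distances. Let $B_k(\bt)$ be the closed ball of radius $k$ for $\bd_m^\bt$ around the position of the root.

For $\xi\ge1$, set
\[
\Phi_d(\xi)=\sqrt\xi\quad(d\le3),\qquad\Phi_4(\xi)=\sqrt{\xi\log(e\xi)},\qquad\Phi_5(\xi)=\xi^{3/4}.
\]
We treat two settings together. The second is needed only for Theorem \ref{snake}.
\begin{itemize}
\item[(I)] $d\le5$, $m=1$ and $\Phi=\Phi_d$.
\item[(II)] $d=4$, $\mu$ is the simple random walk law, $m$ is any power of two, and $\Phi(\xi)=\sqrt\xi\,\log^3(e\xi)$.
\end{itemize}
Constants never depend on $m$. In both settings $\Phi(\xi)/\sqrt\xi$ is nondecreasing, and $\Phi(\lambda\xi)\le C\lambda\Phi(\xi)$ for $\lambda\ge1$.

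Under $\Q$, define
\[
D(s,t)=\bd_m^{\T[s,t]}(X_s,X_t),\qquad D_t=D(0,t),\qquad M(\ell)=\max_{t\le\ell}D_t .
\]
For $s\le t$ we have
\begin{equation}\label{sub}
D_t\le D_s+D(s,t),\qquad D(s,t)\le\lceil(t-s)/m\rceil .
\end{equation}

\begin{proposition}\label{tail}
In settings (I) and (II), there is $C$ such that, for all integers $\ell\ge m$ and $j\ge1$,
\[
\Q\big(M(\ell)\ge Cj\,\Phi(\ell/m)\big)\le2^{-j}.
\]
\end{proposition}

\subsection{Last exits from chemical balls}

Fix $A\ge1$ and integers $b\ge1$, $\ell\ge2$. Put
\[
t_0=\lceil\ell/b\rceil,\qquad U=\{z:\|z\|\le A\sqrt\ell\},\qquad U'=\{z:\|z\|\le2A\sqrt\ell\}.
\]
Let $\cU$ be the event that $X_t\in U$ for all $t\le\ell$.

Let $\bt$ be a spatial tree rooted at $0$. The \emph{level} of one of its positions $z$ is $\bd_m^\bt(0,z)$. Define
\[
\phi_k=h_{B_{k+1}(\bt)\cap U'}-h_{B_k(\bt)\cap U'} .
\]
This function vanishes on $B_k(\bt)\cap U'$. By Lemma \ref{energy},
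\begin{equation}\label{sumphi}
\sum_k\cE(\phi_k)\le C_A\,\ell^{d/2-1}.
\end{equation}
If $z\in U$ has level $k+1\ge2$, set
\[
\psi^\bt(z)=\phi_k(z)=1-h_{B_k(\bt)\cap U'}(z).
\]
Set $\psi^\bt(z)=0$ for all other $z$. Finally, under $\bP$, let $L(z)=\#\{u:|u|\le\ell,\ S_u=z\}$ and
\[
\Sigma=\E\Big[\ind{Z_{t_0}>0}\sum_zL(z)\psi^\T(z)\Big].
\]

\begin{lemma}\label{last}
We have
\[
\frac1\ell\sum_{s=t_0}^{\ell}\E_\Q\big[(D_s-D_{t_0}-2)_+;\,\cU\big]\le\frac{4\,\Sigma}{p_0\,m}.
\]
\end{lemma}

\begin{proof}
Fix $s\in[t_0,\ell]$ and an integer $k$ with $D_{t_0}+1\le k\le D_s-2$. Let $\tau$ be the last time in $[t_0,s]$ with $D_\tau\le k$. By \eqref{sub}, $D_t\le k+1$ for $\tau<t\le\tau+m$. Hence $\tau+m<s$, and $D_t=k+1$ at each of these $m$ times.

For such a time $t$, none of $X_t,\dots,X_s$ belongs to $B_k(\T[0,t])$. Indeed, if $X_i$ did, it would belong to the larger ball $B_k(\T[0,i])$. This would give $D_i\le k$ with $\tau<i\le s$, contrary to the choice of $\tau$.

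Different values of $k$ give disjoint sets of times. So on $\cU$,
\[
m\,(D_s-D_{t_0}-2)_+\le\sum_{t=t_0}^s\ind{D_t\ge2,\ X_t\in U}\,\ind{X_t,\dots,X_s\notin B_{D_t-1}(\T[0,t])}.
\]
Multiply by $\Q(\theta=s)$, which is at least $1/(4\ell)$, sum over $s$, and take expectations. Given $\T[0,t]$ and $\theta\ge t$, the path $(X_t,\dots,X_\theta)$ is a fresh walk stopped at a fresh copy of $\theta$. It therefore avoids a $\T[0,t]$-measurable set $B$ with conditional probability $1-h_B(X_t)\le1-h_{B\cap U'}(X_t)$. We obtain
\[
\frac m{4\ell}\sum_{s=t_0}^{\ell}\E_\Q\big[(D_s-D_{t_0}-2)_+;\,\cU\big]\le\sum_{t=t_0}^\ell\E_\Q\big[\psi^{\T[0,t]}(X_t)\big].
\]
By \eqref{leaf}, the right-hand side is at most
\[
\frac1{p_0}\E\Big[\sum_{t_0\le|u|\le\ell}\psi^\T(S_u)\Big]\le\frac\Sigma{p_0}.\qedhere
\]
\end{proof}

The point of Lemma \ref{last} is that $\psi^\T$ does not depend on a marked individual. One family of nested balls now serves for the whole sum.

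\begin{lemma}\label{key}
In settings (I) and (II), there are $\xi_0$ and $C_{A,b}$, depending on $A$ and $b$, such that $\Sigma/m\le C_{A,b}\,\Phi(\ell/m)$ whenever $\ell\ge\xi_0m$.
\end{lemma}

We prove this now in setting (I). Setting (II) is treated in Section \ref{meso}.

\begin{proof}[Proof in setting (I)]
Take $\ell$ so large that $\sqrt\ell$ exceeds the length of every jump. A site $z\in U$ of level $k+1$ has a neighbour $z'\in B_k(\T)\cap U'$ with $\mu(z-z')>0$, and $\phi_k(z')=0$. For fixed $k$, different sites $z$ give different edges $\{z,z'\}$. By \eqref{sumphi}, the following bound holds for every tree:
\[
\sum_z\psi^\T(z)^2\le C\sum_k\cE(\phi_k)\le C_A\,\ell^{d/2-1}.
\]
Apply the Cauchy--Schwarz inequality first to the sum over $z$ and then to the expectation. With \eqref{kolm}, this gives
\[
\Sigma^2\le C_A\,\ell^{d/2-1}\;\bP(Z_{t_0}>0)\;\E\Big[\sum_zL(z)^2\Big]\le C_{A,b}\,\ell^{d/2-2}\,\E\Big[\sum_zL(z)^2\Big].
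\]
By \eqref{pairs} and \eqref{heat}, the last expectation is at most $C\ell\sum_{i\le2\ell}(i+1)^{1-d/2}$. This is of order $\ell^{3-d/2}$ for $d\le3$, of order $\ell\log\ell$ for $d=4$, and of order $\ell$ for $d=5$. In each case $\Sigma^2\le C_{A,b}\Phi_d(\ell)^2$.
\end{proof}

\subsection{Proof of Proposition \ref{tail}}\label{boot}

Let $\kappa(\ell)$ be the least integer $k\ge1$ such that $\Q(M(\ell)\ge k)\le1/2$. We first observe that
\begin{equation}\label{restart}
\Q\big(M(\ell)\ge j\kappa(\ell)\big)\le2^{-j}.
\end{equation}
Indeed, let $\tau$ be the first time with $D_\tau\ge(j-1)\kappa(\ell)$. Equality holds at $\tau$, because $D$ increases by at most $1$ at each step. If $M(\ell)\ge j\kappa(\ell)$, then $\tau\le\ell$, and by \eqref{sub} $D(\tau,\tau+i)\ge\kappa(\ell)$ for some $i\le\ell$. The strong Markov property and induction on $j$ give \eqref{restart}.

It remains to prove that $\kappa(\ell)\le C\Phi(\ell/m)$ for $\ell\ge m$. By Kolmogorov's maximal inequality, we can fix $A$ such that $\Q(\cU^c)\le1/8$ for all $\ell$. Put $j_b=\lceil\log_2(8(b+1))\rceil$, and fix $b\ge8$ so large that $6j_b/\sqrt b\le1/2$. For $m\le\ell\le bm$ we have $\kappa(\ell)\le b+1$, so assume $\ell>bm$.

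Lemmas \ref{last} and \ref{key} give
\[
\frac1\ell\sum_{s=t_0}^{\ell}\E_\Q\big[(D_s-D_{t_0}-2)_+;\,\cU\big]\le C'\Phi(\ell/m).
\]
(For $\ell<\xi_0m$ this follows from \eqref{sub}.) Put $G=8bC'\Phi(\ell/m)$, and call $s\in[t_0,\ell]$ \emph{bad} if $D_s>D_{t_0}+2+G$. The expected number of bad times on $\cU$ is at most $\ell/(8b)\le t_0/8$. So, with probability at least $3/4$, there are fewer than $t_0$ bad times.

For $0\le i\le b$, let $M_i=\max_{0\le t\le2t_0}D(it_0,it_0+t)$. By \eqref{restart}, with probability at least $7/8$ all these variables are smaller than $j_b\kappa(2t_0)$.

Suppose that both events occur. For $t\le2t_0$ we have $D_t\le M_0$. For $2t_0\le t\le\ell$, choose $i\ge1$ with $(i+1)t_0\le t<(i+2)t_0$. The interval $[it_0,(i+1)t_0)$ contains a time $s$ that is not bad. The tree $\T[0,t]$ contains $\T[0,s]$, $\T[it_0,s]$ and $\T[it_0,t]$. The triangle inequality in its graph gives
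\[
D_t\le D_s+D(it_0,s)+D(it_0,t)\le M_0+2+G+2M_i .
\]
Thus $M(\ell)<G+2+3j_b\kappa(2t_0)$ with probability at least $5/8$. Consequently
\[
\kappa(\ell)\le G+3+3j_b\,\kappa(2t_0).
\]
Since $m\le2t_0\le4\ell/b$, our choice of $b$ gives $3j_b\Phi(2t_0/m)\le\frac12\Phi(\ell/m)$. Induction on $\ell$ now yields $\kappa(\ell)\le C\Phi(\ell/m)$.\qed

\section{Chemical distances: proof of Theorems \ref{main}, \ref{hit} and \ref{other}}\label{discrete}

\subsection{Chaining on the tree}

In this subsection $\ell,\ell',\ell_0$ denote powers of two. Let $\cN_\ell$ be the set of $u\in\T$ such that $\ell$ divides $|u|$ and $H(\T_u)\ge\ell$. For a pseudo-metric $\fd$ on $\T$, put
\[
\Delta_\ell=\max\{\fd(u,v):u\in\cN_\ell,\ v\text{ is an ancestor of }u,\ |u|-|v|\le3\ell\},
\]
with $\max\varnothing=0$. The next two lemmas do not rely on Section \ref{spine}.

\begin{lemma}\label{chain}
Let $\ell_0\le\ell$ and $\omega=\max\{\fd(u,v):d_\T(u,v)\le2\ell_0\}$. If $d_\T(u,v)\le\ell$, then
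\[
\fd(u,v)\le2\omega+3\sum_{\ell_0\le\ell'\le\ell}\Delta_{\ell'} .
\]
\end{lemma}

\begin{proof}
Let $u^{(\ell)}$ be the ancestor of $u$ in generation $\ell(\lfloor|u|/\ell\rfloor-1)_+$. It is fewer than $2\ell$ generations before $u$. Unless it is the root, it is at least $\ell$ generations before $u$, and it belongs to $\cN_\ell$.

It follows that $\fd(u,u^{(\ell_0)})\le\omega$. Also $u^{(2\ell')}$ is an ancestor of $u^{(\ell')}$, at most $3\ell'$ generations earlier, so $\fd(u^{(\ell')},u^{(2\ell')})\le\Delta_{\ell'}$. The same bounds hold for $v$.

Finally, $u^{(\ell)}$ and $v^{(\ell)}$ are both ancestors of the most recent common ancestor of $u$ and $v$, and their generations differ by at most $\ell$. Hence $\fd(u^{(\ell)},v^{(\ell)})\le\Delta_\ell$. Adding these bounds proves the lemma.
\end{proof}

\begin{lemma}\label{count}
Let $\mathcal P$ be a property of spatial trees with a marked leaf. Suppose that, for every $t$, the pair $(\T[0,t],w_t)$ has $\mathcal P$ with $\Q$-probability at most $\varepsilon$. For $\Lambda\ge\ell$, let $E$ be the event that $H(\T)\le\Lambda$ and that $(\T^u,u)$ has $\mathcal P$ for some $u\in\cN_\ell$. Then
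\[
\bP(E)\le C\Lambda\ell^{-2}\varepsilon,\qquad\bP(E,\ \#\T=n)\le C\Lambda\ell^{-4}\varepsilon .
\]
\end{lemma}

\begin{proof}
There are at most $\Lambda/\ell$ possible values of $|u|$. Apply \eqref{m21} to each. The tree $\T'$ must have height at least $\ell$, which has probability at most $C/\ell$. For the second bound, $\T'$ must also have $n+1-\#\T[0,t]$ vertices, and we use \eqref{local}.
\end{proof}

\begin{proposition}\label{uniform}
In settings (I) and (II), let $\lambda\ge1$ and $\Lambda=\lambda\sqrt n$. Given $\#\T=n$, the following holds with probability at least $1-Ce^{-c\lambda}$. We have $H(\T)\le\Lambda$, and for all $\ell\ge m$ and all $u,v$ with $d_\T(u,v)\le\ell$,
\[
\bd_m^\T(S_u,S_v)\le4+C\sum_{m\le\ell'\le\ell\wedge\Lambda}\big(\lambda+\log(\Lambda/\ell')\big)\,\Phi(\ell'/m).
\]
\end{proposition}

\begin{proof}
Take $\fd(u,v)=\bd_m^\T(S_u,S_v)$ and $\ell_0=m$, so that $\omega\le2$. By \eqref{adj}, we may work on the event $H(\T)\le\Lambda$. There $\Delta_{\ell'}=0$ for $\ell'>\Lambda$.

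Let $m\le\ell'\le\Lambda$. Under $\Q$, for $t'=(t-3\ell')_+\le s\le t$,
\[
\bd_m^{\T[0,t]}(X_s,X_t)\le D(t',s)+D(t',t).
\]
The maximum over $s$ is thus stochastically dominated by $2M(3\ell')$. Distances in $\T$ are at most those in $\T^u$. So Proposition \ref{tail}, Lemma \ref{count} and \eqref{kolm} give
\[
\bP\big(\Delta_{\ell'}\ge Cj\,\Phi(\ell'/m),\ H(\T)\le\Lambda\bigm|\#\T=n\big)\le Cn^{3/2}\Lambda\ell'^{-4}2^{-j}\le C(\Lambda/\ell')^42^{-j}.
\]
Choose $j=\lceil\lambda+5\log_2(\Lambda/\ell')\rceil$. The sum of these probabilities over $\ell'$ is at most $C2^{-\lambda}$. Lemma \ref{chain} completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{other}}

Apply Proposition \ref{uniform} in setting (I), with some $\ell\ge2\Lambda$. We have $\Phi_d(\ell')\le\sqrt{\ell'/\Lambda}\,\Phi_d(\Lambda)$ for $\ell'\le\Lambda$. So, with conditional probability at least $1-Ce^{-c\lambda}$,
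\[
\diam\cR\le C\lambda\,\Phi_d(\Lambda)\le C\lambda^2\,\Phi_d(\sqrt n).
\]
This is the required upper bound in each dimension.

For \eqref{lower}, note that $\diam\cR\ge c\|S_u\|$ for every $u$. Take $u$ to be the first individual of maximal generation. Given the tree, $S_u$ is the position of a random walk at time $H(\T)$. By \eqref{heat},
\[
\bP\big(\diam\cR<\varepsilon n^{1/4}\bigm|\#\T=n\big)\le\bP\big(H(\T)<\varepsilon\sqrt n\bigm|\#\T=n\big)+C\varepsilon^{d/2}+o(1).
\]
The variable $H(\T)/\sqrt n$ converges in law to a strictly positive limit \cite{Al}, and \eqref{lower} follows.\qed

\subsection{Proof of Theorem \ref{hit}}

We use two known facts, both valid under \eqref{H}. Write $R=\|x\|$.
\begin{itemize}
\item By \cite[Theorem 1.1]{Zhu}, $\bP_x(Z_\T(K)\ge1)\ge c/(R^2\log R)$ for large $R$.
\item By \cite[Corollary 1.2]{CL}, for each $y\in K$ and conditionally on $Z_\T(K)\ge1$, the variable $Z_\T(\{y\})/\log R$ converges in law to an exponential variable as $R\to\infty$.
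\end{itemize}

Fix $y\in K$ and take $m=1$. For $t\ge1$, put $t'=\lfloor t/2\rfloor$, so that $D_t\le D(0,t')+D(t',t)$. By Proposition \ref{tail}, each term has second moment at most $C\Phi_4(t)^2$. Given either half of the spine with its bushes, translated to start at $0$, the event $X_t=y$ prescribes the displacement of the other half. By \eqref{heat}, this has probability at most $Ct^{-2}$. Hence
\[
\E_{\Q_x}[D_t^2;\,X_t=y]\le C\Phi_4(t)^2t^{-2}.
\]
Now use \eqref{m21}, the Cauchy--Schwarz inequality and \eqref{heat}. For large $R$,
\begin{align*}
\E_x\Big[\sum_{u:\,S_u=y}\bd(x,y)\Big]&\le\sum_{t\ge1}\E_{\Q_x}[D_t;\,X_t=y]\\
&\le C\sum_{t\ge1}\Phi_4(t)\,t^{-2}e^{-cR^2/t}\le\frac{C\sqrt{\log R}}R .
\end{align*}
Markov's inequality and the first fact give
\[
\bP_x\Big(\bd(x,y)>\lambda R\sqrt{\log R},\ Z_\T(\{y\})\ge\varepsilon\log R\ \Big|\ Z_\T(K)\ge1\Big)\le\frac C{\lambda\varepsilon}.
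\]
By the second fact, the conditional probability of $Z_\T(\{y\})<\varepsilon\log R$ has limit superior at most $C\varepsilon$. Take $\varepsilon=\lambda^{-1/2}$ and sum over $y\in K$.\qed

\section{The Brownian snake: proof of Theorem \ref{snake}}\label{cont}

Throughout this section $d=4$ and $\mu$ is the simple random walk law. The logarithm in Theorem \ref{main} diverges in the scaling limit. Setting (II) avoids this problem, because its logarithm involves only the ratio $\ell/m$.

\subsection{Proof of Lemma \ref{key} in setting (II)}\label{meso}

In setting (I), each site of level $k+1$ was next to a zero of $\phi_k$. We now need a nearby set of zeros that has large capacity. Such sets are supplied by the bushes.

\begin{lemma}\label{bush}
There is $c_0>0$ such that the following holds for every $k\ge1$. With $\bP$-probability at least $c_0/k$, the set $\{S_u:|u|\le k\}$ carries a probability measure of energy at most $1/(c_0k)$.
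\end{lemma}

\begin{proof}
Let $\nu=\sum_{k/2\le|u|\le k}\delta_{S_u}$, with total mass $|\nu|$. Then $\E|\nu|\ge k/2$. By \eqref{pairs}, $\E|\nu|^2\le Ck^3$, and by \eqref{kolm}, $\bP(\nu\ne0)\le C/k$. So for a small constant $c_1$,
\[
k/4\le\E\big[|\nu|;\,|\nu|\ge c_1k^2\big]\le\big(Ck^3\,\bP(|\nu|\ge c_1k^2)\big)^{1/2}.
\]
Thus $|\nu|\ge c_1k^2$ with probability at least $c_2/k$.

Next, $\E_\Q[g(0,X_i)]=\sum_{j\ge i}\Q(X_j=0)\le C/(i+1)$. Hence $\E[I(\nu)]\le Ck^2$ by \eqref{pairs}. For large $C_2$, the event $I(\nu)>C_2k^3$ has probability at most $c_2/(2k)$. So, with probability at least $c_2/(2k)$, we have $I(\nu/|\nu|)\le C_2/(c_1^2k)$.
\end{proof}

Put $\xi=\ell/m$. We assume that $\xi$ is large in terms of $A$ and $b$; in particular $t_0\ge m$. Let
\[
J=\lceil C_0\log\xi\rceil,\qquad r=\lceil C_1J\sqrt m\,\rceil,
\]
where $C_0,C_1\ge1$ are large constants. Call $\T$ \emph{regular} if, for every $u\in\T$, the set $F_u=\{S_v:d_\T(u,v)\le m\}$ satisfies:
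\begin{itemize}
\item[(R1)] all its points are within Euclidean distance $r$ of $S_u$;
\item[(R2)] it carries a probability measure of energy at most $C_1J/m$.
\end{itemize}

\begin{lemma}\label{regular}
For suitable $C_0$ and $C_1$,
\[
\bP(Z_{t_0}>0,\ \T\text{ is not regular})\le C\xi^{-2}\ell^{-1}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\xi^2\ell$, so that $\Lambda m^{-2}=\xi^4\ell^{-1}$. By \eqref{kolm}, we may assume that $H(\T)\le\Lambda$.

For (R1), take $\fd(u,v)=\|S_u-S_v\|$. The maximal form of Hoeffding's inequality and Lemma \ref{count} give, for powers of two $\ell'\le m$ and for $a\ge1$,
\[
\bP\big(\Delta_{\ell'}>a\sqrt{\ell'},\ H(\T)\le\Lambda\big)\le C\Lambda\ell'^{-2}e^{-ca^2}.
\]
Choose $a=J+\log(m/\ell')$. The sum over $\ell'$ is at most $C\xi^4\ell^{-1}e^{-cJ^2}$. Outside these events, Lemma \ref{chain} with $\ell_0=1$ shows that $\|S_u-S_v\|\le CJ\sqrt m$ whenever $d_\T(u,v)\le m$. This is (R1).

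If $m\le8J$, a Dirac mass gives (R2). Otherwise put $m'=m/8$ and $k=\lfloor m'/J\rfloor$, so that $k\ge m/(16J)$. For an individual $u$ with $|u|\ge m'$, consider the siblings of the last $m'$ vertices of its ancestral line, $u$ included. Call $u$ \emph{poor} if, for none of these siblings, the descendants within $k$ generations carry a probability measure of energy at most $1/(c_0k)$. This depends only on $(\T^u,u)$.

Under $\Q$, the spine vertices have a sibling independently, each with probability $1-p_1>0$. By Lemma \ref{bush}, $w_t$ is poor with probability at most $(1-c/k)^{m'}\le e^{-cJ}$. By Lemma \ref{count}, $\cN_{m'}$ contains a poor individual with probability at most $C\xi^4\ell^{-1}e^{-cJ}$.

If $Z_{t_0}>0$, every $v\in\T$ is within tree distance $3m'$ of some $u\in\cN_{m'}$ other than the root. Indeed, take $u=v^{(m')}$ when $|v|\ge2m'$. Otherwise take the ancestor in generation $m'$ of an individual of generation $t_0$. If $u$ is not poor, the descendants that witness this are within tree distance $m'+1+k\le3m'$ of $u$. Their positions therefore lie in $F_v$, which gives (R2).

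It remains to choose $C_0$ so that $\xi^4e^{-cJ}\le\xi^{-2}$.
\end{proof}

We now bound $\Sigma$. We have $\psi^\T\le1$, and $\E[(\sum_zL(z))^2]\le C\ell^3$ by \eqref{pairs}. So the trees that are not regular contribute at most
\begin{equation}\label{irreg}
C(\ell^3)^{1/2}(\xi^{-2}\ell^{-1})^{1/2}=Cm .
\end{equation}

Suppose that $\T$ is regular. Partition $\Z^4$ into cubes $V_0$ of side $r$, and let $V$ be the cube of side $7r$ concentric with $V_0$. For $k\ge1$, let $\nu_{V_0,k}$ be the restriction of $L$ to the sites of level $k+1$ in $V_0\cap U$.

If $\nu_{V_0,k}$ charges a site $z$, go back two steps along a geodesic from $z$ to $0$. By (R1), we reach a position $S_w$ of level $k-1$ with $\|S_w-z\|\le2r$. Then $F_w\subset B_k(\T)$, and $F_w$ lies within distance $3r$ of $z$. Hence $F_w\subset V$. Also $F_w\subset U'$, since $3r\le\sqrt\ell$ for large $\xi$. Thus $\phi_k$ vanishes on $F_w$.

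By (R2) and Lemma \ref{poincare}, where $1+7r\sqrt{C_1J/m}\le CJ^{3/2}$, we obtain
\[
\sum_z\nu_{V_0,k}(z)\,\phi_k(z)\le CJ^{3/2}\sqrt{I(\nu_{V_0,k})\,\cE_{V^*}(\phi_k)} .
\]
The cubes $V^*$ have bounded overlap, and
\[
\sum_{V_0,k}I(\nu_{V_0,k})\le Y:=\sum_{|u|,|v|\le\ell}g(S_u,S_v)\ind{\|S_u-S_v\|\le2r}.
\]
The Cauchy--Schwarz inequality and \eqref{sumphi} therefore give
\begin{equation}\label{reg}
\sum_zL(z)\psi^\T(z)\le C_AJ^{3/2}\sqrt{\ell\,Y}.
\end{equation}

By \eqref{heat} and $\sum_{\|z\|\le2r}g(0,z)\le Cr^2$,
\[
\E_\Q\big[g(0,X_i);\,\|X_i\|\le2r\big]\le C\min\{(i+1)^{-1},\ r^2(i+1)^{-2}\}.
\]
Since $r^2\ge m$, \eqref{pairs} yields $\E[Y]\le C\ell r^2\log\xi\le C\ell mJ^3$. Combining this with \eqref{irreg}, \eqref{reg} and \eqref{kolm}, we get
\[
\Sigma\le Cm+C_AJ^{3/2}\sqrt{\ell\;\bP(Z_{t_0}>0)\;\E[Y]}\le C_{A,b}\,J^3\sqrt{\ell m}.
\]
Thus $\Sigma/m\le C_{A,b}\sqrt\xi\,\log^3(e\xi)$, as required.\qed

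\subsection{Construction of the curves}\label{curves}

Let $d_\be(s,t)=\be_s+\be_t-2\min_{[s\wedge t,s\vee t]}\be$ be the tree pseudo-metric on $[0,1]$. We use two known results.

First, almost surely, for every $\varepsilon>0$ there is a random $C_\varepsilon$ such that
\begin{equation}\label{holder}
\|\widehat W_s-\widehat W_t\|\le C_\varepsilon\,d_\be(s,t)^{1/2-\varepsilon}\qquad\text{for all }s,t;
\end{equation}
see \cite[Section 6]{DLG}.

Second, take $p_k=2^{-k-1}$ and condition on $\#\T=n$. Let $u_n(s)$ be the individual visited at step $\lfloor2(n-1)s\rfloor$ of the contour exploration. Then
\begin{equation}\label{JM}
\big((2n)^{-1/2}|u_n(s)|,\ 2(2n)^{-1/4}S_{u_n(s)}\big)_{0\le s\le1}\xrightarrow[n\to\infty]{(\mathrm d)}(\be_s,\widehat W_s)_{0\le s\le1}
\end{equation}
for the uniform topology. This is the theorem of Janson and Marckert \cite{JM}. It is stated there in dimension one, but tightness can be checked coordinate by coordinate, and the finite-dimensional limits follow from the central limit theorem; see also \cite{LL15}. By Skorokhod's theorem, we may assume that \eqref{JM} holds almost surely. The rescaled tree distance between $u_n(s)$ and $u_n(t)$ then converges uniformly to $d_\be(s,t)$.

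A \emph{$\delta$-chain} from $s$ to $t$ with $N$ links is a sequence of pairs $(s_i,t_i)_{1\le i\le N}$ in $[0,1]^2$ such that
\[
d_\be(s_i,t_i)\le\delta,\qquad\widehat W_{s_1}=\widehat W_s,\qquad\widehat W_{t_i}=\widehat W_{s_{i+1}}\ \ (i<N),\qquad\widehat W_{t_N}=\widehat W_t .
\]
Links with $s_i=t_i$ are allowed, so $N$ can always be increased. Put $\delta_j=e^{-j^2}$.

\begin{lemma}\label{refine}
There is $C$ such that, with $a_j=\lceil Cj^5e^j\rceil$, the following holds almost surely for all large $j$. Whenever $d_\be(s,t)\le\delta_{j-1}$, there is a $\delta_j$-chain from $s$ to $t$ with $a_j$ links.
\end{lemma}

\begin{proof}
Fix $j\ge1$. For large $n$, choose powers of two $m$ and $\ell$ with
\[
\tfrac12\delta_j\sqrt{2n}<m\le\delta_j\sqrt{2n},\qquad2\delta_{j-1}\sqrt{2n}\le\ell<4\delta_{j-1}\sqrt{2n}.
\]
Apply Proposition \ref{uniform} in setting (II) with $\lambda=j^2$. Here $\log(\Lambda/m)\le Cj^2$ and $\ell/m\le8e^{2j}$, so $\Phi(\ell/m)\le Cj^3e^j$. Thus, with probability at least $1-Ce^{-cj^2}$,
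\begin{equation}\label{disc}
\bd_m^\T(S_u,S_v)\le a_j\qquad\text{whenever }d_\T(u,v)\le\ell .
\end{equation}
By Fatou's lemma, with probability at least $1-Ce^{-cj^2}$, property \eqref{disc} holds for infinitely many $n$.

Work on this event, and let $d_\be(s,t)\le\delta_{j-1}$. For large $n$, the individuals $u_n(s)$ and $u_n(t)$ are within tree distance $\ell$. Along a subsequence, \eqref{disc} then provides $a_j$ pairs of individuals. Each pair is at tree distance at most $m$, and their positions match up to form a path from $S_{u_n(s)}$ to $S_{u_n(t)}$. Pass to a further subsequence along which the contour times of these individuals converge. By \eqref{JM}, the limits form a $\delta_j$-chain from $s$ to $t$.

The exceptional event does not depend on $s,t$, so the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{snake}]
Work on the almost sure event where \eqref{holder} holds and the conclusion of Lemma \ref{refine} holds for all $j>j_0$. Fix any $s,t\in[0,1]$. By continuity of $\be$, there is a $\delta_{j_0}$-chain from $s$ to $t$ with some number $N_{j_0}$ of links.

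For $j>j_0$, replace each link of the previous chain by a $\delta_j$-chain with $a_j$ links between its two ends. We obtain a $\delta_j$-chain from $s$ to $t$ with $N_j=a_jN_{j-1}$ links. Since $\log N_j=j^2/2+O(j\log j)$,
\[
\delta_j^{1/2}=N_j^{-1+o(1)},\qquad a_{j+1}=N_j^{o(1)} .
\]

Set $\gamma(0)=\widehat W_s$, and let $\gamma(i/N_j)$ be the value of $\widehat W$ at the end of the $i$-th link of the $j$-th chain. These definitions are consistent in $j$. They define $\gamma$ on a dense subset of $[0,1]$, with values in $\widehat W([0,1])$.

By \eqref{holder}, the increments of $\gamma$ between neighbouring points of the $j$-th grid are at most $N_j^{-1+o(1)}$, uniformly. So if $x\in[i/N_j,(i+1)/N_j)$ belongs to a finer grid, then
\[
\|\gamma(x)-\gamma(i/N_j)\|\le\sum_{k>j}a_kN_k^{-1+o(1)}=N_j^{-1+o(1)} .
\]
For grid points with $1/N_{j+1}<|x-x'|\le1/N_j$, it follows that
\[
\|\gamma(x)-\gamma(x')\|\le N_j^{-1+o(1)}=|x-x'|^{1-o(1)} .
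\]
Hence $\gamma$ extends to a curve from $\widehat W_s$ to $\widehat W_t$ that is H\"older continuous of every order smaller than $1$. It stays in $\widehat W([0,1])$ because this set is closed. Its Hausdorff dimension is at most $1$ by the H\"older bounds, and at least $1$ when its endpoints are distinct.
\end{proof}

\appendix

\section{Proof of the lemmas in Section \ref{rw}}\label{app}

Let $P$ be the transition operator of the walk.

\begin{proof}[Proof of Lemma \ref{energy}]
Put $q=1-1/\ell\ge1/2$. Since $\mu$ is symmetric,
\[
\cE_q(f,f')=\langle f,(\mathrm{Id}-qP)f'\rangle
\]
is a symmetric form on square-summable functions. Its quadratic form is $\cE_q(f)=q\,\cE(f)+\ell^{-1}\|f\|_2^2$.

For finite $B$, the function $h_B$ is bounded and summable. It equals $1$ on $B$, and $h_B=qPh_B$ off $B$. So it is $\cE_q$-orthogonal to every square-summable function that vanishes on $B$. Hence, if $f$ is square-summable and equals $1$ on $B$,
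\[
\cE_q(f)=\cE_q(h_B)+\cE_q(f-h_B).
\]
Take $B=B_k$ and $f=h_{B_{k+1}}$, and sum over $k$. The sum telescopes, giving
\[
\sum_k\cE_q(h_{B_{k+1}}-h_{B_k})\le\sup_k\cE_q(h_{B_k}).
\]
The same identity shows that $\cE_q(h_{B_k})\le\cE_q(f_0)$, where
\[
f_0(z)=1\wedge\big(2-\|z\|/(A\sqrt\ell)\big)_+ .
\]
This function is supported on at most $C_A\ell^{d/2}$ sites and has Lipschitz constant at most $\ell^{-1/2}$. Therefore $\cE_q(f_0)\le C_A\ell^{d/2-1}$. Since $\cE\le2\cE_q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poincare}]
Let $\bar f$ be the average of $f$ over $V^*$. Choose $\chi:\Z^4\to[0,1]$ with Lipschitz constant at most $C/R$, equal to $1$ on $V$, and equal to $0$ outside $V^*$ and on its inner boundary. Put $F=\chi(f-\bar f)$. The Poincar\'e inequality on the cube $V^*$ gives
\[
\cE(F)\le C\cE_{V^*}(f)+CR^{-2}\sum_{z\in V^*}(f(z)-\bar f)^2\le C\cE_{V^*}(f).
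\]
Let $\pi$ be a finite measure on $V$. Its potential $g\pi$ satisfies $(\mathrm{Id}-P)g\pi=\pi$ and $\cE(g\pi)=I(\pi)$. The Cauchy--Schwarz inequality for $\cE$ then yields
\[
\Big|\sum_z\pi(z)(f(z)-\bar f)\Big|=|\cE(g\pi,F)|\le C\sqrt{I(\pi)\,\cE_{V^*}(f)} .
\]
With $\pi=\nu'$, this reads $|\bar f|\le C\sqrt{I(\nu')\,\cE_{V^*}(f)}$. Now take $\pi=\nu$. Since $g\ge cR^{-2}$ on $V\times V$, we have $\nu(V)\le CR\sqrt{I(\nu)}$. Adding the bound on $\nu(V)|\bar f|$ gives the result.
\end{proof}

\end{document}
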